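# Supercritical Nonlinear Schrödinger Equations: Blow-up of Small Solutions on the Standard Torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small data global existence fails for the focusing cubic Schrödinger equation on the standard $d$-torus when $d$ is large. The solutions that blow up start from trigonometric polynomials which are arbitrarily small in a Wiener algebra with any prescribed polynomial weight.

**Table of Contents**

1. Introduction and statement of the Theorem
2. Linearized flow
3. Approximate solutions
4. Exact solutions
5. Finite time blow-up

## 1. Introduction and statement of the Theorem

This paper concerns the Cauchy problem
$$iu_t=-\Delta u-|u|^2u,\qquad u(0)=u_0,\tag{1.1}$$
on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. We measure the data in the weighted Wiener algebras, with norms
$$\|u\|_{\ell^1_s}=\sum_{\xi\in\mathbb Z^d}\langle\xi\rangle^s|\hat u(\xi)|,\qquad s\ge0 .$$
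These norms control $H^s$ and, for integer $s$, $C^s$. The free flow preserves them. They are all subcritical: data of norm $\epsilon$ have a solution for a time $c\epsilon^{-2}$. A smooth solution continues as long as it stays bounded.

For $d\le4$, data that are small in $H^1$ give global solutions [Bo, HTT, KV]. For $d\ge5$ the equation is supercritical, and the torus offers no dispersive decay. Wang [W1, W2] stressed that global existence is then not known even for small data. She constructed quasi-periodic solutions and studied the lifespan of nearby ones. We show that small solutions need not be global.

**Theorem.** *For every $s\ge0$ there is $d_0(s)$ with the following property. If $d\ge d_0(s)$ and $\epsilon>0$, there is a trigonometric polynomial $u_0$ on $\mathbb T^d$ with $\|u_0\|_{\ell^1_s}<\epsilon$ whose solution blows up at a finite time $T^*$:*
$$\limsup_{t\uparrow T^*}\|u(t)\|_\infty=\infty .$$

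*Remark.* The dimension does not depend on $\epsilon$, and there is no external parameter. For $s\ge1$ the mass and the energy are small. The Theorem has three limitations. It does not treat the defocusing sign. It does not give smallness in $H^{s'}$ for $s'\ge d/2-1$. It does not bound $T^*$, so it does not decide almost global existence.

Long time stability of small solutions is known under non-resonance conditions: for most data on the circle, in $\ell^1_s$ [BFG], with a random Fourier multiplier [BG], and for most data on certain non-rectangular tori [BC]. On the standard torus, Sobolev norms of small solutions can grow [CKSTT] and even tend to infinity [Ch], but those solutions are global. Blow-up is classical for large data in the focusing case [Gl, Ka]. In the defocusing case it was proved in [MRRS, BCGS] on $\mathbb R^d$, and in [CGSS, O] on $\mathbb T^8$ and $\mathbb T^{12}$. None of these constructions starts from small amplitude. To our knowledge the Theorem is the first blow-up result on the standard torus for (1.1) with data small in a subcritical norm.

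There is also a high frequency form, in the regime of the Corollary of [W2].

**Corollary.** *Let $d\ge d_0(0)$. For every $L\in\mathbb N$ there is a trigonometric polynomial with frequencies in $L\mathbb Z^d$ and $\sum|\hat u_0|\le1$ whose solution blows up in finite time.*

*Proof.* Apply the Theorem with $\epsilon=1/L$ and pass to $Lu(L^2t,L\,\cdot)$. □

*A sketch of the proof*

The obstacle is that the free flow is $2\pi$-periodic. A wave that focuses at time $0$ has already focused at time $-2\pi$, and an earlier strong focusing could not be controlled. The amplitude at the focus must therefore grow by a large factor within one period, although every instability of a small solution is slow.

In sect. 2 we construct a small quasi-periodic solution with two instabilities. The first has a rate $\gamma_0\sim\epsilon^2$. The second is much slower, but it acts on all modes of a large sphere.

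In sect. 3 the second instability amplifies a random field. This field stays pointwise small, but its intensity acts like a hologram in optics: it scatters a plane wave into a sharply peaked one. The scattering is resonant only through the $\mu_0$-th harmonic of the first instability. So the peak grows like $e^{\mu_0\gamma_0t}$, with $\mu_0$ as large as we wish.

In sect. 4 the scattered wave is taken to be a short pulse in the remaining variables, and we pass to exact solutions. In sect. 5 a virial argument shows that the last focusing of the pulse is a blow-up.

Instabilities caused by resonant rectangles appear in [CKSTT, PP]. The expansion in growing exponentials follows Grenier [Gr]. Harmonics of a lower dimensional solution are used to drive resonances in [Ch]. The virial argument adapts those of Glassey [Gl] and Kavian [Ka].

*Conventions.* The parameters
$$K_1,\quad K_2,\quad n,\quad A,\quad \epsilon^{-1},\quad \mu_0,\quad M$$
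are chosen in this order, each large in terms of $s$ and its predecessors. The letter $K$ denotes exponents that depend only on $s$. Constants never depend on $M$, and $o(1)$ refers to $M\to\infty$. Except in the proof of Proposition 3.1, constants do not depend on $A,\epsilon,\mu_0$ either. Haar measures are normalized.

## 2. Linearized flow

Let $d=n+50$, and write the variables as
$$(y,v,\theta,z,x)\in\mathbb T^{40}\times\mathbb T\times\mathbb T^2\times\mathbb T^7\times\mathbb T^n,\qquad y'=(y_1,y_2,y_3),\quad z=(z_0,\dots,z_6).$$
Let $M$ be a large prime, $N=2M^3$ and $a=N^{-s-1}$. Our functions depend on $\theta$ through $\vartheta=(4N\theta_1,2N\theta_2)$. The frequencies dual to $(y,v,\vartheta,z,x)$ are $\xi=(\eta,j,b,\ell,k)$, with $\eta=(\eta',\eta'')$.

Let $\mathcal C$ be the class of functions that are odd in each of $y_1,y_2,y_3$ and whose frequencies satisfy
$$\ell_0\equiv j+b_1+1\pmod 2,\qquad \ell_1\equiv3(b_1+b_2)\pmod 6.\tag{2.1}$$
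It is invariant under (1.1). After a uniform phase rotation and a uniform translation in $\theta_1$, the equation becomes
$$iu_t=Du-|u|^2u,\qquad D=D_0+c_0+c_1b_1,\tag{2.2}$$
where $c_0,c_1$ are free real constants and
$$D_0=|\eta|^2+j^2-4+b_1+4N^2(4b_1^2-5b_1+b_2^2)+|\ell|^2+|k|^2.$$
For even $b_1+b_2$, the bracket vanishes at $(0,0),(1,\pm1)$ and is positive elsewhere. For odd $b_1+b_2$, it equals $-1$ at $b^*=(1,0)$ and is at least $1$ elsewhere.

Put $\psi=2^{3/2}\sin y_1\sin y_2\sin y_3$. Then $\int\psi^2=1$, $\int\psi^4=27/8$ and $\max\psi^2=8$.

**Lemma 2.1.** *There are $c_0=\frac{81}8\epsilon^2+O(\epsilon^4)$, $c_1=O(\epsilon^2)$ and a stationary solution $Q=\sum_bQ_b(y',v)e^{ib\cdot\vartheta}\in\mathcal C$ of (2.2), with real $Q_b$, such that*
$$Q=\psi\,(2\epsilon\cos v+2ae^{i\vartheta_1}\cos\vartheta_2)+Q',\qquad \sum_b(\epsilon/a)^{|b|_\infty}\|Q'_b\|_{C^h}\le C_h\epsilon^3 .\tag{2.3}$$

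*Proof.* Work with functions of $(y',v,\vartheta)$ in $\mathcal C$ that are even in $v$ and $\vartheta_2$ and have real $Q_b$. Use the Wiener algebra with weight $(\epsilon/a)^{|b|_\infty}$, in which the main term has norm $O(\epsilon)$. The kernel of $D_0$ is spanned by its two summands, and $D_0\ge1$ on the complement. Divide the two kernel equations by $\epsilon$ and $a$. They express $c_0$ and $c_0+c_1$ as quantities of size $O(\epsilon^2)$. Together with the equation on the complement they define a contraction for $(Q',c_0,c_1)$. Higher derivatives follow by ellipticity. □

Let $\mathcal Lw=Dw-2|Q|^2w-Q^2\bar w$ and $\mathcal A=-i\mathcal L$. Fixing $(\eta'',\ell,k)$ up to sign defines an invariant *fiber* of $\mathcal C$. On it $\mathcal A$ acts on functions of $(y',v,\vartheta)$. This action depends only on the parities of $\ell_0,\ell_1$ and on $r=|\eta''|^2+|\ell|^2+|k|^2$.

**Proposition 2.2.** *There are $\gamma_0=\frac{27\sqrt3}8\epsilon^2(1+O(\epsilon^2))$ and $\gamma=\frac{27\sqrt3}8a^2(1+O(\epsilon^2))$ such that, on each fiber and for $t\ge0$,*
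$$\|e^{t\mathcal A}\|_{L^2\to L^2}\lesssim\langle t\rangle\times\begin{cases}1&\ell_0,\ell_1\text{ even},\\ e^{\gamma_0t}&\ell_0\text{ odd},\ \ell_1\text{ even},\\ e^{\gamma t}&\ell_1\text{ odd},\ r\ge4N^2,\\ e^{2.9\gamma t}&\ell_1\text{ odd}.\end{cases}$$
*The number $\gamma_0$ is an eigenvalue for $r=1$, $\ell_0$ odd. The number $\gamma$ is an eigenvalue for $r=4N^2$, $\ell_0$ even, $\ell_1$ odd. Their $L^2$-normalized eigenfunctions $e_0,e_1$ are bounded in every $C^h(y',v,\vartheta)$.*

*Proof.* (a) In the first three cases $D_0\ge0$, with integer spectrum, and $\mathcal L-D_0$ is $O(\epsilon^2)$ relative to $1+D_0$. So the Riesz projection $\Pi$ of $\mathcal A$ for the disc of radius $1/2$ is $O(\epsilon^2)$-close to the projection on $\ker D_0$.

On $\ker\Pi$, the conserved form $\operatorname{Re}\langle\mathcal Lw,w\rangle$ is equivalent to $\langle(1+D_0)w,w\rangle$. The flow there is bounded in this norm. Being symplectic, it is bounded in the dual norm as well, hence in $L^2$.

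The kernel of $D_0$ is nontrivial in three fibers only. For $r=0$ it has real dimension $8$. The vectors $iQ,\partial_vQ,\partial_{\vartheta_1}Q,\partial_{\vartheta_2}Q$ lie in $\ker\mathcal A$ and span a Lagrangian subspace of $\operatorname{ran}\Pi$. So $\mathcal A^2\Pi=0$, and the growth is at most linear.

(b) The other two kernels are $\mathbb C\psi$ for $r=1$ and $\mathbb C\psi e^{i\vartheta_1}$ for $r=4N^2$. If $f,g$ have real Fourier coefficients in $\vartheta$, then $\mathcal L(f+ig)=L_+f+iL_-g$, where
$$L_\pm f=Df-2|Q|^2f\mp Q^2\bar f.$$
Let $\lambda_\pm$ be the lowest eigenvalues of $L_\pm$. The range of $\Pi$ is spanned by some $f_0$ and $ig_0$, with $L_+f_0=\nu_+g_0$ and $L_-g_0=\nu_-f_0$. Pairing with the lowest eigenvectors gives $\nu_\pm=\lambda_\pm(1+O(\epsilon^2))$. The eigenvalues of $\mathcal A$ there are $\pm\sqrt{-\nu_+\nu_-}$.

For $r=1$, first order perturbation theory gives $\lambda_\pm=\frac{27}8\epsilon^2(3-4\mp2)+O(\epsilon^4)$.

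For $r=4N^2$, put $\psi_+=Q_{(1,1)}/a=\psi+O(\epsilon^2)$ and $\psi_-=Q_{(-1,-1)}/a=O(\epsilon^2)$. By (2.3), the corresponding components of the equation for $Q$ are
$$(D-2Q_0^2)\psi_+-Q_0^2\psi_-=3a^2\psi^3+O(\epsilon^2a^2),\qquad (D-2Q_0^2)\psi_--Q_0^2\psi_+=O(\epsilon^2a^2).$$
The operator $D$ at $b=\pm(1,1)$, $r=0$ equals $D$ at $b=\pm b^*$, $r=4N^2$. Also, up to $O(\epsilon^2a^2)$,
$$(|Q|^2)_0=Q_0^2+2a^2\psi^2,\quad (Q^2)_0=Q_0^2,\quad (Q^2)_{2b^*}=2a^2\psi^2,$$
while $(|Q|^2)_{\pm2b^*}$ and $(Q^2)_{-2b^*}$ vanish to that order. Take $f=\psi_+e^{i\vartheta_1}\pm\psi_-e^{-i\vartheta_1}$. The $b^*$ component of $L_\pm f$ is $(3-4\mp2)a^2\psi^3+O(\epsilon^2a^2)$, its $-b^*$ component is $O(\epsilon^2a^2)$, and the rest is $O(\epsilon a)$. The spectral gap then gives $\lambda_\pm=\frac{27}8a^2(-1\mp2)+O(\epsilon^2a^2)$.

This proves the assertions on $\gamma_0$ and $\gamma$. The bounds on $e_0,e_1$ follow by ellipticity.

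(c) Let $\ell_1$ be odd, so that $r\ge9$. With $\mathsf V_{bb'}=2(|Q|^2)_{b-b'}$ and $\mathsf K_{bb'}=(Q^2)_{b+b'}$, the components $w=(w_b)$ and $w'=(\bar w_b)$ solve
$$i\dot w=(D-\mathsf V)w-\mathsf Kw',\qquad i\dot w'=-(D-\mathsf V)w'+\mathsf Kw.\tag{2.4}$$
We seek real symmetric $\mathsf X$ and $\mathsf K^*$, with $\mathsf X_{b^*b^*}=0$ and $\mathsf K^*$ supported in the block $(b^*,b^*)$, such that
$$D\mathsf X+\mathsf XD+\mathsf K^*=\mathsf K+\mathsf V\mathsf X+\mathsf X\mathsf V+\mathsf X(\mathsf K-\mathsf K^*)\mathsf X .$$
Let $D_b$ be the block of $D$ at $b$. For $(b,b')\ne(b^*,b^*)$ we have $\min D_b+\min D_{b'}\ge2r-3\ge1$. So the map $\mathsf X\mapsto D_b\mathsf X+\mathsf XD_{b'}$ has the bounded inverse $\int_0^\infty e^{-\tau D_b}\mathsf Xe^{-\tau D_{b'}}d\tau$. A contraction in the norm
$$\sum_c(\epsilon/a)^{|c|_\infty}\sup_{b+b'=c}\|\mathsf X_{bb'}\|$$
gives $\mathsf X=O(\epsilon^2)$ and $\mathsf K^*=(Q^2)_{2b^*}+O(\epsilon^2a^2)$.

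Replace $\mathsf K$ by $\mathsf K-\mathsf K^*$ in (2.4). The resulting flow preserves the form $\|w\|^2-\|w'\|^2$ and the graphs $w'=\mathsf Xw$ and $w=\mathsf Xw'$. These graphs are orthogonal for the form, and it is definite on each. So that flow is unitary for a norm within a factor $1+O(\epsilon^2)$ of the given one. Restoring $\mathsf K^*$ costs a growth rate of at most $16a^2(1+O(\epsilon^2))<2.9\gamma$. □

We also need weights. Let $\varrho(\eta',j,b)\ge0$ be $1$-Lipschitz and even in each variable. The commutator of $\langle\varrho\rangle^h$ with the potentials is bounded by $\langle\varrho\rangle^{h-1}$. By Duhamel's formula and induction,
$$\text{Proposition 2.2 holds for }\|\langle\varrho\rangle^h\hat w\|_2,\text{ with }\langle t\rangle^{2h+1}\text{ in place of }\langle t\rangle.\tag{2.5}$$

## 3. Approximate solutions

We use Weyl's bound in the following form [Bo, Lemma 3.18; KV, sect. 2]. Given $L$ and $t$, choose $m'/m$ in lowest terms with $1\le m\le L$ and $|t/2\pi-m'/m|\le1/(mL)$. Then, for a fixed smooth cutoff $\phi$,
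$$\Big|\sum_{k\in\mathbb Z}\phi(k/L)e^{i(kx-k^2t)}\Big|\lesssim L\kappa_L(t)^{1/2},\qquad \kappa_L(t)=\frac1{m(1+L^2|t/2\pi-m'/m|)}.\tag{3.1}$$
Note that $\int_0^{2\pi}\kappa_L^\alpha\,dt\lesssim L^{-2}$ for $\alpha>2$.

Let $q_0=2+10^{-5}$, and let $n(1/2-1/q_0)>2$. If $f$ on $\mathbb T^n$ has spectrum in $\{|k|^2=r,\ |k|_\infty\le M\}$, then
$$|\hat f|\le M^{2-n}\quad\Longrightarrow\quad\|f\|_q\lesssim M^{-n/q},\qquad q_0\le q\le\infty.\tag{3.2}$$
Indeed, the projection on the sphere is the time average of $e^{it(\Delta+r)}$. By (3.1) and interpolation, its cutoff version has norm $O(M^{n(1-2/q)-2})$ from $L^{q'}$ to $L^q$. Taking $q=\infty$ shows that the sphere has $O(M^{n-2})$ such points, so $\|f\|_2\lesssim M^{1-n/2}$. The $TT^*$ argument gives (3.2).

*The random field*

Let $\rho(k)=\prod_i(M-|k_i|)_+$ if $|k|^2$ is odd, and $\rho(k)=0$ otherwise. Since $\sum\rho\ge M^{2n}/3$, there is $R<nM^2$ with $\sum_{|k|^2=R}\rho\ge M^{2n-2}/3n$. Put
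$$S(x)=\frac{\sum_{|k|^2=R}\rho(k)e^{ik\cdot x}}{\sum_{|k|^2=R}\rho(k)},\qquad F(k)=\mathbf 1[\,|k|^2\equiv R\bmod M\,]-\frac1M .$$
Then $S(0)=1$, and $S$ satisfies the bounds in (3.2).

Let $I=\{(l,k):|l|\le nM^2,\ k\in[0,M)^n\}$. By Lagrange's theorem there are $\varpi\in\mathbb Z^4$, depending only on $l^2+|k|^2$, such that the vectors
$$\zeta^\pm_{l,k}=(\pm N,\pm3,l,\varpi;k)\in\mathbb Z^7\times\mathbb Z^n$$
have length $2N$. Let $G^\pm$ be jointly circular Gaussian vectors indexed by $I$, each with identity covariance. Prescribe
$$\mathbb E\,G^+_{l,k}\overline{G^-_{l',k'}}=M^{-n/2}F(k-k')\quad\text{if }l=l'+1,\ \ l^2+|k|^2=l'^2+|k'|^2,\tag{3.3}$$
and $0$ otherwise. Such vectors exist because this matrix has norm at most $1$. To see this, write
$$F(k)=M^{-1}\sum_{h=1}^{M-1}e^{2\pi ih(|k|^2-R)/M}.$$
By Gauss sums, the circulant $F(k-k')$ has norm at most $M^{n/2}$. Tensoring with a shift and restricting to diagonal blocks do not increase the norm.

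Define the real field
$$g=|I|^{-1/2}\sum_{\pm}\sum_I G^\pm_{l,k}e^{i\zeta^\pm_{l,k}\cdot(z,x)}+\text{c.c.}$$
For given $k,k'$, the conditions in (3.3) have one solution $(l,l')$ if $|k-k'|^2$ is odd, and none otherwise. In the first case $\zeta^+-\zeta^-=(\ell^\circ;k-k')$, with $\ell^\circ=(2N,6,1,0,0,0,0)$. So the pairs with difference $(\ell^\circ;k)$ have total weight
$$\mathfrak w(k)=|I|^{-1}M^{-n/2}F(k)\rho(k)=O\big(M^{n/2-4}\cdot M^{2-n}|F(k)|\big).\tag{3.4}$$

We use the norms $\|f\|_{q,h}=\sum_{|\alpha|\le h}\|(N^{-2}\partial)^\alpha f\|_q$, in the original variables. For $f=\sum_\ell f_\ell(x)e^{i\ell\cdot z}$ we also put
$$[f]=\sum_\ell\sum_{|\alpha|\le2n}\Big(\|(M^{-1}\partial_x)^\alpha f_\ell\|_\infty+M^{n/4}\|(M^{-1}\partial_x)^\alpha f_\ell\|_4\Big).$$

Below we choose $p=(p_0,p_1,0,\dots,0)\in\mathbb Z^7$, with $p_0$ even, $p_1\in6\mathbb Z$ and $N^2/4\le|p|\le N^2$. It defines a *grading* $\omega(\ell,k)$ as follows. If $\ell_0$ is odd, $\omega=\gamma_0$. Otherwise $\omega=\min(\nu,3)\gamma$, where $\nu$ is the least number of vectors $\pm\zeta^\pm$ whose sum equals $(\ell,k)$ modulo $\mathbb Zp$.

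The function $\omega$ is even and subadditive. It bounds the growth rate in Proposition 2.2. Indeed, if $\ell_1$ is odd and $\omega<3\gamma$, then $(\ell,k)\in\pm\zeta^\pm+\mathbb Zp$, so $r\ge4N^2$.

**Proposition 3.1.** *Let $\sigma=N^{-K_1}$ and $T=n\gamma^{-1}\log M$. There are arbitrarily large $\mu_0$ for which the following holds for infinitely many $M$, with $\beta=N^{-1/\mu_0}$ and $\Gamma=\mu_0\gamma_0$. There are $p$, a function $U(t)\in\mathcal C$ independent of $y_4,\dots,y_{40}$, and a function $\varphi(t,z,x)$, such that for $t\le1$ and any prescribed $h$:*

*(i) $U=Q+U^0+U^1$. Here $U^0$ depends only on $(t,y',v,\vartheta,z_0)$ and is $O(\beta^{1/2}e^{\gamma_0t})$ in $C^h$ of these variables, and $\|U^1\|_{\infty,h}\le\sigma N^K$. The function $U$ solves (2.2) up to $O(M^{-10n})$ in $\|\cdot\|_{\infty,h}$.*

*(ii) Let $W(t,z,x)$ be the average of $2|U|^2$ over $(y,v,\theta)$. Then*
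$$\|i\varphi_t+\Delta\varphi+W\varphi\|_2\le\sigma N^KM^{-n/2}.$$

*(iii) $\varphi=\varphi^c+\varphi^r$, with $\|\varphi^c\|_2+\|\varphi^r\|_\infty\le\sigma^{-2}N^KM^{-n/2}$ and $[\varphi^c]\lesssim e^{\Gamma t}$. For some $p^*$, $[\varphi^c-e^{ip^*\cdot z}S]=o(1)$ when $|t|\le N^{-5}$.*

*(iv) $\|U(-T)\|_{\ell^1_s}\lesssim\epsilon$ and $\|\varphi(-T)\|_{\ell^1_0}\le\sigma^{-2}N^KM^{-n/2}$.*

*Up to a uniform phase rotation, all these functions are finite sums of terms $e^{\Lambda t}f$, and the bounds hold term by term. On the spectrum of $f$ we have $\omega\le\Lambda$, $|k|=O(M)$ and $|\ell|=O(N^2)$. The frequencies of $\varphi$ have $\ell_0$ even and $\ell_1\in6\mathbb Z$.*

*Proof.* **Step 1: formal series.** Put $\Lambda_{\mu\nu}=\mu\gamma_0+\nu\gamma$. We seek $U=\sum\beta^\mu\sigma^\nu e^{\Lambda_{\mu\nu}t}U_{\mu\nu}$, with
$$U_{00}=Q,\qquad U_{10}=e_0\cos z_0,\qquad U_{01}=e_1g.$$
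The other coefficients solve
$$(\Lambda_{\mu\nu}-\mathcal A)U_{\mu\nu}=i\sum U_{\mu_1\nu_1}\overline{U_{\mu_2\nu_2}}U_{\mu_3\nu_3}.\tag{3.5}$$
The sum is over indices that add up to $(\mu,\nu)$, none being equal to it.

The frequencies of $U_{\mu\nu}$ have $\ell_0\equiv\mu$ and $\ell_1\equiv\nu\pmod2$. By Proposition 2.2 the resolvent in (3.5) is always $O(\gamma^{-2})$. It is $O(1)$ if $\mu\ge2$ or $(\mu,\nu)=(1,1)$, and by (2.5) this remains true in $H^h(y',v,\vartheta)$. In particular the $U_{\mu0}$ are bounded with all derivatives, and their $z_0$-frequencies have size at most $\mu$.

Let $W_{\mu\nu}$ be the coefficients of $W$. By (2.1) they vanish unless $\mu$ and $\nu$ are even, and $W_{00}$ is a constant. We seek $\varphi$ as a constant multiple of
$$e^{i(W_{00}-|p|^2)t+ip\cdot z}\sum_{\mu}\sum_{\nu=0,2}\beta^\mu\sigma^\nu e^{\Lambda_{\mu\nu}t}\varphi_{\mu\nu},\qquad\varphi_{00}=1.\tag{3.6}$$
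With the Fourier multiplier $H(\ell,k)=|p+\ell|^2-|p|^2+|k|^2$, the coefficients solve
$$(H-i\Lambda_{\mu\nu})\varphi_{\mu\nu}=\sum_{(\mu',\nu')\ne(0,0)}W_{\mu'\nu'}\,\varphi_{\mu-\mu',\nu-\nu'}.\tag{3.7}$$
The inverse has norm at most $\Lambda_{\mu\nu}^{-1}$.

**Step 2: choice of $\mu_0$ and $p$.** Let $w_\mu$ and $\phi_\mu$ be the coefficients of $e^{-i\mu z_0}$ in $W_{\mu0}$ and $\varphi_{\mu0}$. Then
$$(\mu^2-2\mu p_0-i\mu\gamma_0)\phi_\mu=\sum_{\mu'=1}^\mu w_{\mu'}\phi_{\mu-\mu'},\qquad\phi_0=1.\tag{3.8}$$
Pass to a sequence of $M$ along which $\gamma_0$ and all the $w_\mu$ converge, and consider the limit of (3.8). The $\cos2z_0$ component of $U_{20}$ is $O(\epsilon)$, since its forcing is $O(\epsilon)$ and $D_0\ge4$ there. Hence $w_2=\frac12+O(\epsilon^2)\ne0$.

There are two cases. If $w_\mu\ne0$ for arbitrarily large $\mu$, take such a $\mu$ as $\mu_0$. Then $\phi_{\mu_0}=-w_{\mu_0}/(2\mu_0p_0)+O(p_0^{-2})$ is nonzero for large even $p_0$. If only finitely many $w_\mu$ are nonzero, take $p_0=0$. Then infinitely many $\phi_\mu$ are nonzero, since otherwise the product of the last nonzero $w$ and the last nonzero $\phi$ would contradict (3.8).

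In both cases we get an arbitrarily large $\mu_0$, necessarily even, with $\phi_{\mu_0}$ bounded away from zero.

Let $\mathbf e$ be the first unit vector of $\mathbb Z^7$. Put $\ell^*=\ell^\circ-\mu_0\mathbf e$ and $p^*=p+\ell^*$. Choose $p_1\in6\mathbb Z$ with $0\le H(\ell^*,0)+R<72$. Then $p_1=-N^2/3+O(N)$. For bounded $l$ and $|k|=O(M)$,
$$H(\ell^\circ+l\mathbf e,k)=|k|^2-R+4N(l+\mu_0)+O(1),\qquad H(-\ell^\circ+l\mathbf e,k)=8N^2+O(N).\tag{3.9}$$
Recall that $R$ and $|k|^2$ are $O(M^2)=o(N)$.

**Step 3: pointwise bounds.** Write $X\prec L$ if every moment of $X/L$ is bounded. Express $G^\pm$ through a standard real Gaussian vector, and let $dU_{\mu\nu}$ be the derivative with respect to that vector. We measure it in operator norm, with values in $\|\cdot\|_{2,h}$.

Fix $K$ with $N^K\ge\gamma^{-4}N^{51}$, and put $\mathsf k_\nu=(2\nu-1)K$. We claim that for $\nu\ge1$ and all $h$,
$$\|U_{\mu\nu}\|_{2,h}+M^{n/2}\|dU_{\mu\nu}\|\prec N^{\mathsf k_\nu-51},\qquad \|U_{\mu\nu}\|_{\infty,h}\prec N^{\mathsf k_\nu}.\tag{3.10}$$
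Equation (3.5) is elliptic at the scale $N^{-2}$, so derivatives cost nothing in these norms. We use induction on $\nu$, and for fixed $\nu$ on $\mu$.

The first bound holds for $U_{01}$, since $|I|\ge M^n$. In (3.5), a term with at least two factors of positive $\nu$-index is $\prec N^{\mathsf k_\nu-K}$. So is $M^{n/2}$ times its derivative. Every other term is an earlier $U_{\mu'\nu}$, or its conjugate, times bounded functions. Only the steps $\mu=0,1$ cost $\gamma^{-2}$. This gives the first bound.

Let $\nu$ be odd. Then $\mathbb EU_{\mu\nu}=0$. The $x$-frequencies are $O(M)$, so Sobolev's inequality in the other $50$ variables gives $\|f\|_\infty\lesssim N^{50}M^{n/2}\|f\|_{2,26}$. Thus the value of $U_{\mu\nu}$ at any point has gradient $\prec N^{\mathsf k_\nu-1}$. The same holds for its scaled derivatives. The Gaussian Poincaré inequality $\|X-\mathbb EX\|_{L^q}\le C_q\|\nabla X\|_{L^q}$ [Pi] bounds these values by $N^{\mathsf k_\nu-1}$. Sobolev's inequality from $L^q$, with $q$ large, gives the second bound.

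Let $\nu$ be even, so that $b_1+b_2$ is even. On such functions $e^{-\tau D}$, $0<\tau\le1$, is uniformly bounded on $L^\infty$. It also maps $L^2$ to $L^\infty$ with a norm depending only on $\tau$. In $\vartheta$ this follows from the heat kernel when $\tau N^2\le1$, and by summing the multiplier when $\tau N^2\ge1$. In the other variables it is the heat kernel itself. Now write
$$f=e^{-\tau_0D}f+\int_0^{\tau_0}e^{-\tau D}Df\,d\tau,$$
with $\tau_0$ small, to absorb the bounded potentials. This gives
$$\|U_{\mu\nu}\|_\infty\lesssim\|U_{\mu\nu}\|_2+\|\text{right side of (3.5)}\|_\infty,\tag{3.11}$$
and completes the proof of (3.10).

The same arguments apply to (3.7). With a larger $K$, for all $\mu$,
$$\|\varphi_{\mu2}\|_2+\|\varphi_{\mu2}-\mathbb E\varphi_{\mu2}\|_\infty\prec N^K.$$
Now let $\mu<\mu_0$. Only boundedly many values of $(\ell_0,\ell_1)$ occur in $\varphi_{\mu2}$. By (3.9), on each of them $H$ is minus the Laplacian in the remaining variables plus a constant bounded below. So the analogue of (3.11) applies, and
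$$\|\varphi_{\mu2}\|_\infty\prec N^K\qquad(\mu<\mu_0).\tag{3.12}$$

**Step 4: the mean.** The function $\varphi_{\mu2}$ is quadratic in $G$. The pairs $(\zeta,-\zeta)$ contribute to its mean a function of $z_0$ of size $O(N^K)$. Let $f_\mu$ be the contribution of the pairs in (3.3). It has frequencies $(\pm\ell^\circ+l\mathbf e,k)$ with $|l|\le\mu$.

In $U_{\mu1}$, the coefficient of a given Gaussian at the $z_0$-shift $l$ is bounded in every $H^h(y',v,\vartheta)$. If $l\ne0$, then $|D_0|\ge N$ on the modes with $|\eta'|,|j|,|b|\le N^{1/4}$, so this coefficient is $o(1)$. In $U_{\mu2}$, the coefficient of a pair from (3.3) is $O(N^{-2})$, since $D_0\ge3N^2$ there.

Hence the Fourier coefficients of $\mathbb EW_{\mu2}$ at these frequencies are $O(|\mathfrak w(k)|)$. At $(\ell^\circ-\mu\mathbf e,k)$ they equal $(4+o(1))\mathfrak w(k)$ for $\mu=0$, and $o(1)\mathfrak w(k)$ for $\mu\ge1$.

Insert this in (3.7) and use (3.9). By induction on $\mu$,
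$$\hat f_\mu(\ell,k)=O(|\mathfrak w(k)|/N)\quad(\ell\ne\ell^*),\qquad \hat f_\mu(\ell^*,k)=O\big(|\mathfrak w(k)|/\langle|k|^2-R\rangle\big).$$
For $|k|^2=R$ we have, more precisely,
$$\hat f_{\mu_0}(\ell^*,k)=\mathfrak w(k)\,\frac{4\phi_{\mu_0}+o(1)}{H(\ell^*,0)+R-i\Lambda_{\mu_02}}.$$
Apply (3.2) and (3.4) on each sphere $|k|^2=r$. The factor $F$ is $O(1/M)$ unless $r\equiv R\pmod M$. So the frequencies $\ell\neq\ell^*$ contribute a relative error $O(M/N)$, and the spheres $r\ne R$ a relative error $O(M^{-1}\log M)$. Thus, for some $\mathfrak c$ with $|\mathfrak c|\asymp M^{n/2-4}$,
$$[f_\mu]\lesssim|\mathfrak c|,\qquad[\mathfrak c^{-1}f_{\mu_0}-e^{i\ell^*\cdot z}S]=o(1),\qquad \|f_\mu\|_2\le N^K.$$

**Step 5: summation.** Truncate the series for $U$ at a fixed order so high that (i) holds. Truncate (3.6) at the same order in $\mu$, and multiply it by $(\mathfrak c\sigma^2\beta^{\mu_0})^{-1}$. This factor is $O(\sigma^{-2}N^KM^{-n/2})$.

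By Chebyshev's inequality, fix $G$ so that the finitely many bounds we use hold with an extra factor $N$. Let $\varphi^c$ consist of the terms $f_\mu$ with $\mu\ge\mu_0$. Then (iii) follows from Steps 3 and 4, since $\beta=o(1)$. The residual in (ii) has $\nu\ge4$, or $\mu$ beyond the truncation.

For (iv), note that $\|Q\|_{\ell^1_s}\lesssim\epsilon+aN^s$. A term with $\nu\ge1$ carries the factor $e^{-\nu\gamma T}=M^{-n\nu}$. This beats the loss $M^{n/2}N^K$ in passing from $\|\cdot\|_{2,h}$ to $\ell^1_s$. The assertions on the spectra follow from the construction. □

## 4. Exact solutions

Let
$$\lambda=N^{K_2},\qquad t_*=-A\lambda^{-2},\qquad t_+=\lambda^{-2}\log^2\lambda,\qquad\kappa=\kappa_\lambda^{20}.$$
Fix a nonzero Schwartz function $f_0$ on $\mathbb R^{40}$ with compactly supported Fourier transform. Let $\Phi(t,y)$ be the free wave on $\mathbb T^{40}$ that equals the periodization of $\lambda f_0(\lambda y)$ at $t=0$.

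Divide $\mathbb T^n$ into cubes of side $2\pi/M$. By (3.2), and since $S$ has frequencies $O(M)$, there are $O(A^{200q_0})$ cubes on which $\sup|S|>A^{-200}$. Let $\chi$ be a cutoff, smooth at the scale $1/M$, equal to $1$ on these cubes and supported near them. Hölder's inequality and interpolation give
$$\mathfrak m:=M^n\|\chi S\|_2^2\lesssim A^{0.002},\qquad[(1-\chi)S]\lesssim A^{-25}.\tag{4.1}$$

Choose integers $\Xi_i=\lambda^{1+i/100}+O(1)$ for $1\le i\le6$, with $\Xi_4$ odd and $\Xi_5,\Xi_6$ even. Put $\Xi'=(\Xi_1,\Xi_2,\Xi_3)$ and $y^0=\frac\pi2(\sqrt5-1)(1,1,1,0,\dots,0)$. Define the Galilean transformation
$$\mathcal T_0\Psi=e^{-itD}\big[e^{i\Xi\cdot(y',v,\vartheta)}(e^{-it\Delta}\Psi)(y-y^0)\big].$$
It is a translation followed by multiplication by a plane wave, and it maps solutions of (1.1) to solutions of (2.2). Let $\mathcal T\Psi$ be the signed sum of the eight reflections of $\mathcal T_0\Psi$ in $y'$. It is odd in $y_1,y_2,y_3$.

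**Proposition 4.1.** *There is a solution $u\in\mathcal C$ of (2.2) on $[-T,t_*]$ such that $u(-T)$ is a trigonometric polynomial with $\|u(-T)\|_{\ell^1_s}\lesssim\epsilon$. The solution $\tilde u$ with*
$$\tilde u(t_*)=u(t_*)-A\,\mathcal T(\Phi\chi Se^{ip^*\cdot z})$$
*exists on $[t_*,t_+]$. On the cell $\Omega_t=\{y'+(y^0)'+2t\Xi'\in(0,\pi)^3\}$, the function $V=\mathcal T_0^{-1}\tilde u$ satisfies*
$$\lambda^{-1}|V|+\lambda^{-2}|\nabla V|+\lambda^{-3}|\nabla^2V|+|y||V|\lesssim A^{-15}.\tag{4.2}$$

*The norms*

Split frequency space smoothly into boxes $\square$ of side $\lambda$ in $\eta$, of side $M$ in $k$, and with a single value of $(j,b,\ell)$. With $|\xi|$ the length of the frequency in the original variables, put
$$\|f\|_{\mathcal H}=\lambda^{19}M^{n/2}\sum_\square\langle\lambda^{-1.1}\xi_\square\rangle^2\|f_\square\|_2,\qquad\|f\|_{\mathcal M}=\sum_\square\langle\lambda^{-1.1}\xi_\square\rangle^2\|f_\square\|_\infty .$$
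Then $\mathcal M$ is an algebra, and
$$\|fg\|_{\mathcal H}\lesssim\|f\|_{\mathcal M}\|g\|_{\mathcal H},\qquad\|f\|_{\mathcal M}\lesssim\lambda\|f\|_{\mathcal H}.$$
For $f(y,z,x)$ at time $t$, let $\pi_l=\lambda(e^{iy_l}-1)$ and
$$\|f\|_{\mathcal Y}=\sum_{|\alpha|\le2000}\big\|\langle\eta/\lambda\rangle^{1000}\langle(\ell,k)/N^2\rangle^2\pi^\alpha e^{-it\Delta}f\big\|_{\mathcal H}.$$

**Lemma 4.2.** *We have*
$$\|f\|_{\mathcal M}\lesssim\lambda\kappa\|f\|_{\mathcal Y},\qquad\|f\bar gh\|_{\mathcal Y}\lesssim\lambda^2\kappa^2\|f\|_{\mathcal Y}\|g\|_{\mathcal Y}\|h\|_{\mathcal Y}.$$
*The first bound also holds for $\lambda^{-|\alpha|}\partial^\alpha f$ with $|\alpha|\le2$. It holds for $\pi_lf$ with an extra factor $\langle\lambda^2t\rangle$.*

*Proof.* On a box, the kernel of $e^{it\Delta_y}$ is $O(\lambda^{40}\kappa)$, by (3.1) and Galilean invariance. By Cauchy–Schwarz, $\|f\|_{L^1_y}\lesssim\lambda^{-20}\|\langle\pi\rangle^{40}f\|_{L^2_y}$. Together with Bernstein's inequality in $x$, this gives the first bound, with weights to spare. Commuting $\pi_l$ with $e^{it\Delta}$ costs $\langle\lambda^2t\rangle$ and one derivative $\lambda^{-1}\partial_{y_l}$.

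The operator $\mathcal G=e^{it\Delta}e^{iy_l}e^{-it\Delta}$ is Galilean, so $\mathcal G(f\bar gh)=\mathcal Gf\,\overline{\mathcal Gg}\,\mathcal Gh$. Hence $\lambda(\mathcal G-1)$ obeys a discrete Leibniz rule. At most one factor receives more than $1000$ differences. Estimate that factor in $L^2$, and the other two by the first bound. □

Functions of $(z,x)$ commute with $\mathcal G$, and $\Phi$ satisfies the same bounds in the variable $y$ alone. So a factor $\Phi\varphi$ in a product may be measured by the $\mathcal M$ norm of $\varphi$, with the weight $\langle(\ell,k)/N^2\rangle^2$. This is allowed as long as another factor is measured in $\mathcal Y$, or two factors are measured by $[\,\cdot\,]$.

Define $t_1<0$ by $e^{\gamma_0t_1}=T^{-23}$, and note that $T\le N^{2s+3}$. From now on every norm at time $t$ is *graded*. This means that it is replaced by
$$\inf\sum_\Lambda e^{\Lambda(t_1-t)_+}\|f_\Lambda\|,$$
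over finite decompositions $f=\sum f_\Lambda$ with $\omega\le\Lambda$ on the spectrum of $f_\Lambda$. Nothing changes for $t\ge t_1$. All product estimates persist, since $\omega$ is subadditive.

Use (2.5) with $h=10$ and with $\varrho$ the distance to a box and its reflections. For $t'\le t\le1$ it gives, in graded norms,
$$\|e^{(t-t')\mathcal A}f\|_{\mathcal H}\lesssim\langle t'\rangle^{21}e^{\gamma_0[(t-t_1)_+-(t'-t_1)_+]}\|f\|_{\mathcal H}.\tag{4.3}$$
By Proposition 3.1, $\|U\|_{\mathcal M}\lesssim\epsilon$ and
$$\|U-Q\|_{\mathcal M}+\|W-W_{00}\|_{\mathcal M}\lesssim\beta^{1/2}e^{\gamma_0\max(t,t_1)}+\sigma N^K.\tag{4.4}$$

*Proof of Proposition 4.1.* For $t>t_*$ replace $\varphi^c$ by $\varphi^c-\chi Se^{ip^*\cdot z}$, and modify $\varphi$ accordingly. Put
$$\mathfrak a(t)=Ae^{\Gamma t}+\sigma^{1/2}e^{\gamma_0(t-t_1)_+}\quad(t\le t_*),\qquad\mathfrak a(t)=A^{-15}\quad(t_*<t\le t_+).$$
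Then $A[\varphi^c]\lesssim\mathfrak a$, by (4.1) and because $e^{\Gamma t_1}\le\sigma$. Let
$$\mathfrak p=(1+\lambda^2\kappa)(\mathfrak a+\mathfrak a^2)+\beta^{1/2}e^{\gamma_0\max(t,t_1)}+\sigma^{1/4}.$$
We claim that
$$\int_{-T}^{t_*}\langle t\rangle^{21}\mathfrak p\,dt\lesssim A^{-17},\qquad\int_{t_*}^{t_+}\mathfrak p\,dt\lesssim A^{-15}.\tag{4.5}$$
The second bound is immediate. For the first, the terms containing $\beta$ or $\sigma$ are $o(1)$, and $\int\langle t\rangle^{21}A^2e^{\Gamma t}dt$ is small for large $\Gamma$. It remains to treat $A^2\lambda^2\kappa e^{\Gamma t}$.

- The arc around $t=0$ gives at most $CA^2\int_A^\infty\tau^{-20}d\tau\lesssim A^{-17}$.
- The arcs with denominator $m\ge m_0$ give $O(A^2m_0^{-18})$.
- The remaining arcs are at distance $\gtrsim1/m_0$ from $0$, and give $O(A^2e^{-c\Gamma/m_0})$.

Choose $m_0$ large and then $\Gamma$ large. This is where the fast growth of the peak is used.

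**Step 1: the averaged equation.** We solve
$$i\Psi_t+\Delta\Psi+W\Psi+|\Psi|^2\Psi=0,\qquad\Psi=A\Phi\varphi+e,\qquad e(-T)=0.$$
The remainder $e$ is continuous at $t_*$, so $\Psi$ jumps there with $\varphi$. Assume $\|e\|_{\mathcal Y}\le\mathfrak a$. Then $\|\Psi\|_{\mathcal Y}\le\sigma^{-2}N^K$, whereas $\|\varphi^r\|_{\mathcal M}\le\lambda^{-10}$ because $n$ is large. So Lemma 4.2 and the comment after it give
$$\|\Psi\|_{\mathcal M}\lesssim\lambda\kappa\mathfrak a,\qquad\|\Psi^2\|_{\mathcal H}+\||\Psi|^2\|_{\mathcal H}\lesssim\lambda\kappa\mathfrak a^2,\qquad\||\Psi|^2\Psi\|_{\mathcal Y}\lesssim\lambda^2\kappa^2\mathfrak a^3.\tag{4.6}$$
By (4.4) and Proposition 3.1(ii),
$$\|(i\partial_t+\Delta+W_{00})e\|_{\mathcal Y}\lesssim\mathfrak p\,\mathfrak a.$$
After $t_*$ there is a further source of size $N^K$, whose time integral is $o(1)$.

By (4.5), $\|e\|_{\mathcal Y}\lesssim A^{-17}\mathfrak a$ up to $t_*$. Hence $\|e\|_{\mathcal Y}\lesssim A^{-16}$ on $[t_*,t_+]$. The bootstrap closes on both intervals.

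**Step 2: two errors.** Let $\Psi'$ be the smooth cutoff of $\Psi$ to $|\eta|\le\lambda^{1.005}$. Then $\|\Psi-\Psi'\|_{\mathcal H}\le\lambda^{-5}\sigma^{-2}N^K$.

First consider the oscillating term
$$\mathcal O=(2|U|^2-W)\mathcal T\Psi+U^2\overline{\mathcal T\Psi}.$$
Expand both potentials in Fourier series in $(y',v,\vartheta)$, with frequency $\xi'$. The terms with $|\xi'|>N^3$ are smaller than any fixed power of $N$, and the first potential has no term $\xi'=0$. Let $D^\circ=D-|\ell|^2-|k|^2$. For $\xi$ in the spectrum of $\mathcal T\Psi'$ and $|\xi'|\le N^3$,
$$|D^\circ(\xi+\xi')-D^\circ(\xi)|\ge\lambda^{1.01}\quad(\xi'\ne0),\qquad D^\circ(\xi'-\xi)+D^\circ(\xi)\ge\lambda^2.$$
In the first inequality, the last nonzero component of $\xi'$ dominates, by the choice of $\Xi$.

Replace $\Psi$ by $\Psi'$ in $\mathcal O$, and divide each term by the corresponding expression. Call the result $\mathcal K$. Derivatives in $(z,x)$ cost at most $N^K$, so the equation for $\Psi$ gives
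$$\lambda\|\mathcal K\|_{\mathcal H}\le\sigma,\qquad\lambda\|(i\partial_t-\mathcal L)\mathcal K+\mathcal O\|_{\mathcal H}\le\sigma(1+\lambda^2\kappa).\tag{4.7}$$

Second, the product of two different reflected pulses, with or without a conjugate, has $\mathcal H$ norm at most $\lambda^{-3}$. This is clear when $\kappa\le\lambda^{-5}$. Otherwise $t=2\pi m'/m+t'$, with $m\le\lambda^{1/4}$ and $|t'|\lesssim\lambda^{-7/4}$.

At time $2\pi m'/m$ the free flow in $y$ is a combination of translations by $\frac{2\pi}m\mathbb Z^{40}$. During the time $t'$, the frequencies in question travel less than $\lambda^{-0.7}$. By the weights in $\mathcal Y$, each box component of $\mathcal T_0\Psi'$ is therefore negligible outside the $\lambda^{-2/3}$-neighborhood of $y^0+\frac{2\pi}m\mathbb Z^{40}$. The number $(\sqrt5-1)/2$ is badly approximable. So this set is at distance $\gtrsim m^{-2}\ge\lambda^{-1/2}$ from each of its other reflections, which proves the claim.

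**Step 3: the true equation.** Write the solution as $U+\mathcal T\Psi+e'$. Choose $e'(-T)$ arbitrarily small so that the initial datum is a trigonometric polynomial in $\mathcal C$. By Proposition 3.1(iv), its $\ell^1_s$ norm is at most
$$C\epsilon+CA\lambda^{1+1.1s}\sigma^{-2}N^KM^{-n/2}\lesssim\epsilon .$$
Keep $e'$ continuous at $t_*$. The solution is then $u$ before $t_*$, and $\tilde u$ after $t_*$.

Assume $\lambda\|e'\|_{\mathcal H}\le\mathfrak a$, so that $\|e'\|_{\mathcal M}\lesssim\mathfrak a$. We estimate the terms of $\lambda(i\partial_t-\mathcal L)(e'-\mathcal K)$ in $\mathcal H$.

- The residual of $U$, the error in (4.7) and the products of different pulses are $O(\sigma(1+\lambda^2\kappa))$.
- The terms linear in $U$ and quadratic in one pulse are $O(\lambda^2\kappa\mathfrak a^2)$, by (4.6).
- The terms containing $e'$ are $O(\mathfrak p\,\mathfrak a)$, by (4.4) and (4.6).

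The total is $O(\mathfrak p\,\mathfrak a)$. The function $\mathfrak a(t)e^{-\gamma_0(t-t_1)_+}$ is nondecreasing up to $t_*$. So (4.3), (4.5) and (4.7) give $\lambda\|e'\|_{\mathcal H}\lesssim A^{-17}\mathfrak a$ up to $t_*$, and $\lambda\|e'\|_{\mathcal H}\lesssim A^{-16}$ afterwards. The bootstrap closes. The solutions are bounded, so they exist and are smooth.

It remains to check (4.2). We have $\|U+e'\|_{\mathcal M}\lesssim\epsilon+A^{-15}\lesssim A^{-15}$, and after $\mathcal T_0^{-1}$ each derivative costs at most $\lambda^{1.1}$. The pulse $\Psi$ satisfies (4.2) by Lemma 4.2, since $\kappa\lesssim\langle\lambda^2t\rangle^{-20}$ here. The other seven pulses are negligible on $\Omega_t$, as in Step 2. □

## 5. Finite time blow-up

*Proof of the Theorem.* We show that $u$ cannot be continued smoothly to $t_+$. Suppose that it can, and put $w=\mathcal T_0^{-1}(u-\tilde u)$. This function vanishes on the walls of $\Omega_t$, because $u$ and $\tilde u$ are odd.

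Rescale $w$ and $V$ by $f\mapsto\lambda^{-1}f(\lambda^{-2}t,\lambda^{-1}\cdot)$. Time now runs over $[-A,\log^2\lambda]$. The walls are at distance $\asymp\lambda$ from the origin, and their velocity $\mathbf v$ is $O(\lambda^{0.1})$. Integrals are over the cell, with Lebesgue measure in $y$ and $M^n$ times Haar measure in the other variables.

By (4.2) and the equation for $V$,
$$|V|+|\nabla V|+|V_t|+\langle y\rangle|V|\le\varsigma:=CA^{-15}.\tag{5.1}$$
Up to an error smaller than any power of $\lambda$,
$$w(-A)=A\,(e^{-iA\Delta}f_0)(y)\,\chi Se^{ip^*\cdot z},$$
where the last factors are written in the unscaled variables.

*The virial inequalities*

We have $iw_t+\Delta w+\mathcal N=0$, with $\mathcal N=|V+w|^2(V+w)-|V|^2V$. Put
$$P=\tfrac14|V+w|^4-\tfrac14|V|^4-\operatorname{Re}(|V|^2V\bar w)\ge0 .$$
Let $\phi_0$ be a smooth periodic function on $\mathbb T$, equal to $\tau^2$ near $0$, with $\phi_0\asymp\operatorname{dist}(\tau,0)^2$ and $-\frac1{40}\le\phi_0''\le2$. Set
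$$\phi=|y'|^2+\lambda^2\sum_{l\ge4}\phi_0(y_l/\lambda).$$
Then $\nabla^2\phi\le2$, $\Delta\phi\ge5$ and $\Delta^2\phi=O(\lambda^{-2})$. With $\mathbf n$ the outer normal to the walls, define
$$\mathcal V=\int(1+\phi)|w|^2,\qquad J=2\int\nabla\phi\cdot\operatorname{Im}(\bar w\nabla w),\qquad E=\int\Big(\tfrac12|\nabla w|^2-P\Big),$$
$$Y=\int|w|^4,\qquad B=4\int_{\text{walls}}(y'\cdot\mathbf n)|\partial_{\mathbf n}w|^2\ge0.$$
The balance laws are
$$\partial_t|w|^2=-2\operatorname{div}\operatorname{Im}(\bar w\nabla w)-2\operatorname{Im}(\bar w\mathcal N),$$
$$\partial_t\operatorname{Im}(\bar w\nabla w)=-2\operatorname{div}\operatorname{Re}(\nabla\bar w\otimes\nabla w)+\nabla\big(\tfrac12\Delta|w|^2+\operatorname{Re}\bar w\mathcal N-2P\big)+2\,\partial_VP\cdot\nabla V,$$
$$E'=-\int\partial_VP\cdot V_t-\tfrac12\int_{\text{walls}}(\mathbf v\cdot\mathbf n)|\partial_{\mathbf n}w|^2 .$$
The quantities $\bar w\mathcal N-|w|^4$ and $P-\frac14|w|^4$ are $O(|V||w|^3+|V|^2|w|^2)$. Also $\partial_VP=O(|w|^3+|V||w|^2)$. Use (5.1) and $\langle y\rangle|w|^3\le|w|^4+\langle y\rangle^2|w|^2$. With $\mathcal E=C\varsigma(Y+B+\mathcal V)$, we obtain
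$$\mathcal V'\le J+\mathcal E,\qquad J'\le16E-Y-B+\mathcal E,\qquad E'\le\mathcal E.\tag{5.2}$$
The Cauchy–Schwarz inequality gives
$$J^2\le C\,\mathcal V\,(E+CY+C\mathcal V).\tag{5.3}$$

*A blow-up criterion*

Let $L=-J$, and fix a small constant $c_*>0$. Suppose that at some time $t\le0$,
$$c_*L\ge\max(\mathcal V,E,1).\tag{5.4}$$
While (5.4) holds, (5.3) gives $Y\ge cL^2/\mathcal V\ge cL/c_*$. Then (5.2) gives $L'\ge(Y+B)/2$ and $\mathcal V',E'\le C\varsigma L'$. So (5.4) persists, and
$$L'\ge L,\qquad L'\ge cL^2/\mathcal V.$$
Conservation of mass for $u$ and $\tilde u$ bounds $\mathcal V$ by $\lambda^C$. The first inequality gives $L\ge\lambda^C$ after a time $O(\log\lambda)$. The second then makes $L$ infinite after a further time $O(1)$, which is a contradiction. So (5.4) fails throughout $[-A,0]$.

*An upper bound for the potential energy*

Let $\mathfrak s=\sup_{[-A,0]}\max(\mathcal V,E,1)$. Denote values at $t=-A$ by the subscript $0$. We have $\mathcal V_0,|J_0|,|E_0|\le A^5$, and $L\le\mathfrak s/c_*$ on $[-A,0]$. Integrating the second inequality in (5.2) gives
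$$\int_{-A}^0(Y+B)\,dt\lesssim A\mathfrak s+A^5,\qquad\text{hence}\qquad\int_{-A}^0\mathcal E\,dt\lesssim\varsigma(A\mathfrak s+A^5).$$
Integrating all three inequalities gives
$$\mathcal V(t)+\int_{-A}^t(t-t')Y\,dt'\le\mathcal V_0+(t+A)J_0+8(t+A)^2E_0+CA^2\varsigma(A\mathfrak s+A^5).$$
Together with the inequality for $E$, this shows that $\mathfrak s\lesssim A^7$. So the last term is $O(1)$.

Now take $t=0$. Since $P\ge0$,
$$\mathcal V_0+AJ_0+8A^2E_0\le\int\big(|w|^2+|(y-2iA\nabla_y)w|^2\big)\Big|_{t=-A}+o(1)\lesssim A^2\mathfrak m.$$
Here we used $(y-2iA\nabla)e^{-iA\Delta}=e^{-iA\Delta}y$, and the fact that derivatives in $(z,x)$ cost only $O(N^2/\lambda)$. Thus
$$\int_{-A}^0|t|\,Y\,dt\lesssim A^2\mathfrak m.\tag{5.5}$$

*A lower bound*

Let $\chi_0\ge0$ be a fixed bump function such that $\operatorname{Re}S\ge1/2$ on the support of $\chi_0(Mx)$. Put
$$\Theta=(e^{it\Delta}f_0)(y)\,\chi_0(Mx)e^{ip^*\cdot z},$$
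cut off at distance $c\lambda$ from the origin in $y$. On $[-A,0]$ it solves the free equation up to $o(1)$ in $L^2$. Moreover,
$$|\langle w,\Theta\rangle(-A)|\gtrsim A,\qquad\|\Theta\|_4^4\lesssim\langle t\rangle^{-40},\qquad\|\Theta\|_{4/3}^4\lesssim\langle t\rangle^{40}.$$
Let $\tau=A^{2/41}$, so that $\mathfrak m\lesssim\tau^{1/4}$ by (4.1). We have $|\mathcal N|\lesssim|w|^3+\varsigma^2|w|$. By Hölder's inequality and (5.5), the pairing $\langle w,\Theta\rangle$ varies on $[-A,-\tau]$ by at most
$$C(A^2\mathfrak m)^{3/4}\Big(\int_\tau^\infty t^{-43}dt\Big)^{1/4}+O(1)\lesssim A\,\mathfrak m^{3/4}\tau^{-1/4}\lesssim A\tau^{-1/16}.$$
So $|\langle w,\Theta\rangle|\gtrsim A$ on $[-2\tau,-\tau]$. On this interval, Hölder's inequality gives $Y\gtrsim A^4\tau^{-40}=A^2\tau$. Therefore
$$\int_{-A}^0|t|\,Y\,dt\gtrsim A^2\tau^3,$$
which contradicts (5.5) for large $A$.

Hence $u$ blows up by the time $t_+$. Translate time by $T$, and return from (2.2) to (1.1). The datum is a trigonometric polynomial with $\ell^1_s$ norm $O(\epsilon)$. The number $n=d-50$ only had to be large in terms of $s$, and $\epsilon$ is arbitrarily small. □
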